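\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\par\medskip\noindent\textit{Proof.}\ }
\newcommand{\sect}[1]{\par\bigskip\medskip\centerline{\textbf{#1}}\nobreak\medskip}

\title{The Hodge standard conjecture for uniruled fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\textbf{Abstract.} We prove Grothendieck's standard conjecture of Hodge type, in its original definite form, for all smooth projective uniruled fourfolds in any characteristic, for every polarization and every Weil cohomology. We also determine the signature of the intersection form on their cycles of codimension two modulo numerical equivalence. The uniruling may be inseparable. We assume neither resolution of singularities for fourfolds nor any of the other standard conjectures.
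\end{quote}

\sect{Introduction}

\noindent
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of any characteristic, and let $L$ be an ample divisor on $X$. Chow groups $\CH^i(X)$ are taken with rational coefficients. Fix a Weil cohomology $H^*$, and let $A^i(X)$ be the image of $\CH^i(X)$ in $H^{2i}(X)$. The Hodge standard conjecture [6], [12] in codimension $i\le n/2$ asserts that
$$(-1)^i\,\alpha^2L^{n-2i}>0\quad\text{for every nonzero }\alpha\in A^i(X)\text{ with }L^{n-2i+1}\alpha=0 .$$
It is classical for $i\le1$, so for a fourfold only $i=2$ is in question.

We write $\equiv$ for numerical equivalence, and put $N^i(X)=\CH^i(X)/{\equiv}$ and $\rho_i(X)=\dim N^i(X)$. A fourfold $X$ is \emph{uniruled} if there is a dominant rational map $Y\times\PP^1\dashrightarrow X$ with $\dim Y=3$. This map is allowed to be inseparable.

\head{Theorem 1.} \textit{Let $X$ be a smooth projective uniruled fourfold, and let $L$ be any ample divisor on $X$.}

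(i) \textit{The Hodge standard conjecture holds for $(X,L)$. That is, $\alpha^2>0$ for every nonzero $\alpha\in A^2(X)$ with $L\alpha=0$.}

(ii) \textit{If $\alpha\in\CH^2(X)$ satisfies $L\alpha\equiv0$ and $\alpha\not\equiv0$, then $\alpha^2>0$. The intersection form on $N^2(X)$ has signature}
$$\bigl(\rho_2(X)-\rho_1(X)+1,\ \rho_1(X)-1\bigr).$$

Each part says more than the inequality $\alpha^2\ge0$ for primitive cohomology classes. Part (i) also excludes nonzero primitive algebraic classes which are numerically trivial. Part (ii) applies to cycles which are primitive only numerically. These distinctions would disappear if homological and numerical equivalence were known to agree on $X$. For uniruled fourfolds that problem contains the same problem for all threefolds, and we do not solve it, see (2.8).

In characteristic $0$ the conjecture follows from the Hodge--Riemann relations. In characteristic $p$, Milne [17] reduced the case of abelian varieties to the Hodge conjecture for complex abelian varieties of CM type, a proof of which is given in the preprint [21]. Ancona [2] proved the statement (ii) for abelian fourfolds, and squares of K3 surfaces are treated in [8]. Ito [9] studied the conjecture on blow-ups, for polarizations close to the pull-back of an ample class. For certain projective bundles see [14], and for an explicit form on Hermitian hypersurfaces see [7].

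Theorem 1 is a counterpart of the theorem of Conte and Murre [4] that complex uniruled fourfolds satisfy the Hodge conjecture. Two difficulties are absent from that setting. First, we cannot resolve $Y\times\PP^1\dashrightarrow X$ by blowing up smooth centers, and an arbitrary alteration destroys the ruling. Second, positivity does not pass formally from a generically finite cover to $X$. The pull-back of $L$ is only nef and big, and a class which it annihilates can have negative square, see (2.7).

We meet the first difficulty by altering only the base of the ruling. For the second we work with an invariant that involves no polarization. For a smooth projective fourfold $Z$, let $\nu(Z)$ be the number of negative eigenvalues of the intersection form on $N^2(Z)$. The terminology in the next statement is recalled in (1.4).

\head{Theorem 2.} \textit{Let $Z$ be a smooth projective fourfold.}

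(i) \textit{Assume that $Z$ is a split semistable curve of genus $0$ over a smooth projective threefold, with a section, and smooth outside a strict normal crossing divisor. Then $\nu(Z)=\rho_1(Z)-1$.}

(ii) \textit{Assume that $\nu(Z)=\rho_1(Z)-1$, and let $Z\to X$ be a surjective morphism to a smooth projective fourfold. Then $\nu(X)=\rho_1(X)-1$.}

\medskip
Part (i) comes from a decomposition of the relative diagonal. We use the method applied to conic bundles by Nagel and Saito [19]: relative correspondences of degree $0$ are divisor classes on the fiber square, and they can be computed from the components of the fibers over points of codimension one. The resulting formula is of the same kind as the divisor relations on spaces of stable maps in [15]. In part (ii) we perturb a nef and big class to an ample one and pass to the limit, as de Cataldo and Migliorini do in [3]. The only positivity needed in either part is the Hodge index theorem for divisors.

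Theorem 1 and the criterion of Miyaoka and Mori [18] give the following, where $H^*$ is $\ell$-adic cohomology for any prime $\ell$ invertible in $k$.

\head{Corollary 1.} \textit{Let $X$ be smooth projective of dimension $n\ge4$, and let $L$ be very ample with}
$$(K_X+(n-4)L)\,L^{n-1}<0 .$$
\textit{Then the Hodge standard conjecture holds for $(X,L)$ in codimension $2$, and hence in every codimension if $n\le5$. In particular it holds for all smooth Fano fourfolds, among them the smooth hypersurfaces of degree at most $5$ in $\PP^5$.}

\medskip
Section 1 collects the known results on divisors and families of curves that we need. Section 2 contains the proofs.

\sect{1. Preliminaries}

\noindent
Varieties are integral, and a zero-cycle is identified with its degree. We use [5] for intersection theory. For a smooth projective variety the spaces $N^i$ are finite dimensional, the pairing $N^i\times N^{n-i}\to\Q$ is perfect, and correspondences preserve numerical equivalence.

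\head{1.1. Divisors.}
A numerically trivial divisor has a nonzero multiple which is algebraically equivalent to zero [16]. Hence
\begin{equation}\tag{1.1.1}
A^1(Y)=N^1(Y)\quad\text{for every smooth projective variety }Y.
\end{equation}

Let $B,B'$ be nef classes on a smooth projective fourfold $Z$. The Hodge index theorem says that the quadratic form $D\mapsto BB'D^2$ on $N^1(Z)$ has at most one positive eigenvalue, and that it is nondegenerate if $B=B'$ is ample. (For ample classes the first assertion follows by restriction to a smooth complete intersection surface, and the nef case is a limit of the ample case.) We shall use the following consequence. If $M,D\in N^1(Z)$ satisfy $BB'M^2>0$ and $BB'MD=0$, then
\begin{equation}\tag{1.1.2}
BB'D^2\le0,\quad\text{with equality only if }BB'D\equiv0 .
\end{equation}
Indeed, the form is negative semidefinite on $M^\perp$. An isotropic vector of $M^\perp$ is therefore orthogonal to $M^\perp$, as well as to $M$.

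\head{1.2. The index of a fourfold.}
Let $X$ be a smooth projective fourfold with an ample divisor $L$, and put
$$P=\{\alpha\in N^2(X)\mid L\alpha\equiv0\}.$$
This is the orthogonal complement of $L\cdot N^1(X)$. By (1.1), the intersection form on $L\cdot N^1(X)$ is nondegenerate of signature $(1,\rho_1(X)-1)$. Thus $N^2(X)=P\oplus L\cdot N^1(X)$, and the form is nondegenerate on $P$. It follows that
\begin{equation}\tag{1.2.1}
\nu(X)\ge\rho_1(X)-1,
\end{equation}
and that the following conditions are equivalent (compare [2]):

\smallskip
(a) equality holds in (1.2.1);

(b) $\alpha^2\ge0$ for all $\alpha\in P$;

(c) $\alpha^2>0$ for all nonzero $\alpha\in P$.

\head{1.3. Irreducible divisors through a subvariety.}
Let $g:Y\to Y'$ be a generically finite surjective morphism of projective varieties of dimension at least $2$. Let $L$ be ample on $Y'$, and let $V\subset Y'$ be a closed subset such that $g^{-1}(V)$ has codimension at least $2$. Then for $m\gg0$ there is a divisor $G\in|mL|$ containing $V$ such that the support of $g^*G$ is irreducible.

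To see this, take $m$ so large that the sections of $mL$ vanishing on $V$ define an immersion of $Y'\setminus V$ in a projective space. The image of $Y\setminus g^{-1}(V)$ in that space has dimension at least $2$. So the inverse image of a general hyperplane is irreducible by Bertini's theorem [11, Th.~6.3], which is valid in every characteristic. No component of the Cartier divisor $g^*G$ lies in $g^{-1}(V)$, for reasons of dimension.

\head{1.4. Semistable curves.}
Following [10], a \emph{semistable curve} is a flat proper morphism $f:Z\to S$ whose geometric fibers are connected curves with at most ordinary double points. It is \emph{split} if, for every point $s\in S$, the irreducible components of $Z_s$ are smooth and geometrically irreducible over $k(s)$, and the singular points of $Z_s$ are $k(s)$-rational. Both notions are stable under base change. If the arithmetic genus is $0$, the geometric fibers are trees of projective lines. We need two theorems of de Jong.

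\smallskip
(a) Given a projective variety $S'$ over $k$ and a proper closed subset of it, there is an alteration $S\to S'$ with $S$ smooth projective such that the inverse image of the subset is a strict normal crossing divisor [10, Th.~4.1].

(b) Let $S$ be a smooth variety, and let $Z'\to S$ be a split semistable curve which is smooth outside a strict normal crossing divisor. Then there is a projective modification $Z\to Z'$, with center in the singular locus of $Z'$, such that $Z$ is regular and $Z\to S$ is again a split semistable curve, smooth outside the same divisor [10, Prop.~3.6].

\head{1.5. Stable maps.}
Let $X$ be a projective variety over $k$ with a fixed polarization. The stack $\overline{\mathcal M}_{0,1}(X,d)$ of one-pointed stable maps of genus $0$ and degree $d$ is a proper Artin stack over $k$ in every characteristic [1]. A family of such maps over a base $S$ consists of a projective semistable curve of genus $0$ over $S$, a section contained in its smooth locus, and a morphism from the curve to $X$, subject to the stability condition. By Chow's lemma for stacks [20, Th.~1.1], there is a proper surjective morphism from a projective $k$-scheme onto $\overline{\mathcal M}_{0,1}(X,d)$.

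\head{1.6. Tails.}
Consider a split semistable curve of genus $0$ over a discrete valuation ring, with smooth generic fiber, regular total space and a section $\sigma$. The dual graph of the closed fiber is a tree. We take as its root the component $C_0$ which meets $\sigma$. Removing an edge $\eps$ divides the tree into two parts. The \emph{tail} $T_\eps$ is the sum of the components in the part not containing $C_0$.

The tail meets the union of the other components transversally in one rational point, and the whole fiber has degree $0$ on each component. Hence for a component $C$ we have $T_\eps\cdot C=1$ if $C$ is the end of $\eps$ nearer to the root, $T_\eps\cdot C=-1$ if $C$ is the other end, and $T_\eps\cdot C=0$ otherwise. If $\eps'\ne\eps$, then $T_{\eps'}$ contains both ends of $\eps$ or neither. Therefore
\begin{equation}\tag{1.6.1}
T_\eps\cdot T_{\eps'}=-\delta_{\eps,\eps'} .
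\end{equation}
A component $C'$ lies in $T_\eps$ exactly when $\eps$ is on the path from $C_0$ to $C'$. Summing along this path gives
\begin{equation}\tag{1.6.2}
\sum_{\eps\,:\,C'\subset T_\eps}T_\eps\cdot C=\delta_{C,C_0}-\delta_{C,C'} .
\end{equation}
Finally, if $\sum_Cm_C\,C$ has degree $0$ on every component, then $C\mapsto m_C$ is a harmonic function on a finite connected graph. So it is constant.

\head{1.7. The correspondences defined by the tails.}
Let $f:Z\to S$ be as in Theorem 2(i), with section $\sigma$. Since $Z$ and $S$ are smooth, $f$ is smooth along $\sigma(S)$. For every prime divisor $D\subset S$ we apply (1.6) over the local ring $\mathcal O_{S,D}$. The tree has edges only if $D$ is a component of the given strict normal crossing divisor, and then $D$ is a smooth projective surface.

Let $\mathcal E$ be the finite set of the edges of all these trees. For $\eps\in\mathcal E$, let $D_\eps\subset S$ be the corresponding surface, and let $\overline T_\eps\subset Z$ be the closure of $T_\eps$. It is a reduced divisor on $Z$, and it maps to $D_\eps$ with fibers of dimension at most $1$. Embedding it in $D_\eps\times Z$, we get a correspondence
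$$\Gamma_\eps=[\overline T_\eps]\in\CH_3(D_\eps\times Z).$$
Correspondences act from the first factor to the second. We put
$$\kappa_\eps=({}^t\Gamma_\eps)_*:\CH^2(Z)\to\CH^1(D_\eps).$$

\sect{2. Proof of the theorems}

\head{2.1. Proposition.} \textit{Let $X$ be a projective uniruled fourfold. Then there are $f:Z\to S$ as in Theorem} 2(i) \textit{and a surjective morphism $e:Z\to X$.}

\pf
Let $Y\times\PP^1\dashrightarrow X$ be dominant with $\dim Y=3$, and put $K=k(Y)$. On the generic fiber this map extends to a morphism $u:\PP^1_K\to X_K$, which is not constant because $\dim X>\dim Y$. With the marked point $\infty$ it is a $K$-point of $\overline{\mathcal M}_{0,1}(X,d)$ for some $d>0$. Let $Q$ be a projective scheme covering this stack as in (1.5). The point lifts to $Q(K')$ for a finite extension $K'/K$. Let $Y'$ be a projective model of $K'$, and let $S_1$ be the closure of the graph of $Y'\dashrightarrow Q$.

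Over the projective threefold $S_1$ we now have a projective semistable curve $Z_1\to S_1$ of genus $0$ with generic fiber $\PP^1_{K'}$, a section in its smooth locus, and a morphism $Z_1\to X$ extending $u$. This morphism is dominant, hence surjective.

Next we make the curve split. For a closed point $s\in S_1$, choose a very ample divisor $G$ on $Z_1$ meeting the fiber over $s$ transversally at smooth points. Over some open neighborhood of $s$, the divisor $G$ is finite \'etale and lies in the smooth locus of $Z_1\to S_1$. Being ample, it meets every component of every geometric fiber. Cover $S_1$ by finitely many such neighborhoods. Let $S_2$ be the normalization of $S_1$ in a finite extension of $K'$ which splits the generic fibers of all the corresponding divisors $G$. A finite \'etale cover of a normal variety is trivial if it is generically trivial. So for every point $s\in S_2$, each geometric component of the fiber over $s$ contains a smooth $k(s)$-rational point.

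It follows that the components of this fiber are geometrically irreducible. They are smooth, since the genus is $0$. Each node is the scheme-theoretic intersection of two components and has length one, so it is rational. Thus $Z_1\times_{S_1}S_2$ is split over $S_2$.

Apply (1.4)(a) to $S_2$ and the locus of singular fibers, and then apply (1.4)(b) to $Z_1\times_{S_1}S\to S$. This gives $Z$, with its morphisms to $S$ and $X$. The section lifts to $Z$, because it does not meet the center of the modification. $\square$

\head{2.2. Proposition.} \textit{In the notation of} (1.7), \textit{there is $\psi\in\CH^1(S)$ such that every $\alpha\in\CH^2(Z)$ satisfies}
\begin{equation}\tag{2.2.1}
\alpha=f^*\sigma^*\alpha+\sigma_*f_*\alpha+f^*(\psi\cdot f_*\alpha)-\sum_{\eps\in\mathcal E}(\Gamma_\eps)_*\kappa_\eps(\alpha).
\end{equation}
\textit{Consequently}
\begin{equation}\tag{2.2.2}
\alpha^2=2\,\sigma^*\alpha\cdot f_*\alpha+\psi\cdot(f_*\alpha)^2-\sum_{\eps\in\mathcal E}\kappa_\eps(\alpha)^2 .
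\end{equation}

\pf
Put $W=Z\times_SZ$, and let $\pi:W\to S$ be the projection. It is flat with reduced fibers of pure dimension $2$, and its generic fiber is $\PP^1\times\PP^1$. So $W$ is a variety of dimension $5$. A prime divisor of $W$ which does not dominate $S$ dominates a prime divisor $D\subset S$. It is then the closure $[C\times C']$ of $C\times_{k(D)}C'$, where $C,C'$ are components of the fiber of $f$ over the generic point of $D$. We have $\pi^*D=\sum_{C,C'}[C\times C']$.

Let $\Delta\subset W$ be the diagonal, and define Weil divisors
$$\Sigma_1=\sigma(S)\times_SZ,\qquad \Sigma_2=Z\times_S\sigma(S),\qquad
\Theta_\eps=\sum_{C,C'\subset T_\eps}[C\times C'],$$
$$E=\Delta-\Sigma_1-\Sigma_2+\sum_{\eps\in\mathcal E}\Theta_\eps .$$
The divisor $E$ is principal on the generic fiber of $\pi$. Hence there is a rational function $\varphi$ on $W$ with
$$E=\operatorname{div}(\varphi)+\sum_D\ \sum_{C,C'}m(C,C')\,[C\times C'] .$$
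We show that $m(C,C')$ depends only on $D$.

Fix $D$ and $C'$, and let $R'$ be the local ring of $Z$ at the generic point of $C'$. Since the fibers of $f$ are reduced, a uniformizer $t$ of $\mathcal O_{S,D}$ is also a uniformizer of $R'$. Localizing $W$ in the second factor gives $Z\times_S\Spec R'$. Near a node this has the \'etale local equation $xy=t$, so it is regular. It is therefore a curve as in (1.6), with the same rooted tree as that of $D$.

On this localization, $\Delta$ is a section through a smooth point of the component $C'$, the divisor $\Sigma_1$ is the section $\sigma$, and $\Sigma_2$ is empty. The divisor $\Theta_\eps$ becomes $T_\eps$ if $C'\subset T_\eps$, and $0$ otherwise. By (1.6.2), the degree of $E$ on a component $C$ is
$$\delta_{C,C'}-\delta_{C,C_0}+\sum_{\eps\,:\,C'\subset T_\eps}T_\eps\cdot C=0 .$$
By the last assertion of (1.6), $m(C,C')$ is independent of $C$. The same argument with the factors exchanged shows that it is independent of $C'$. So for some divisor $\psi$ on $S$ we have
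\begin{equation}\tag{2.2.3}
\Delta=\Sigma_1+\Sigma_2+\pi^*\psi-\sum_{\eps\in\mathcal E}\Theta_\eps\quad\text{in }\CH_4(W).
\end{equation}

Push this relation forward to $Z\times Z$. The cycle $\Sigma_2$ is the graph of $\sigma\circ f$ and $\Sigma_1$ is its transpose. They act as $\sigma_*f_*$ and $f^*\sigma^*$ respectively. The cycle $\pi^*\psi$ is the flat pull-back by $f\times f$ of $\psi$ placed on the diagonal of $S\times S$. It acts by $\alpha\mapsto f^*(\psi\cdot f_*\alpha)$.

It remains to check that $\Theta_\eps=\Gamma_\eps\circ{}^t\Gamma_\eps$. The intersection in $Z\times D_\eps\times Z$ which defines this composition is $\overline T_\eps\times_{D_\eps}\overline T_\eps$. It has the expected dimension $4$, and its part over a proper closed subset of $D_\eps$ has dimension at most $3$. Its components are thus the closures of the $C\times C'$ with $C,C'\subset T_\eps$. Each has multiplicity one, because $\overline T_\eps\to D_\eps$ is smooth at the generic point of every component. This proves (2.2.1). Intersecting with $\alpha$ and using the projection formula gives (2.2.2). $\square$

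\head{2.3. Lemma.} \textit{Let $e:Z\to X$ be a surjective morphism of smooth projective fourfolds. Let $L$ and $A$ be ample divisors on $X$ and $Z$, and put $M=e^*L$. If $D\in N^1(Z)$ satisfies $MAD\equiv0$, then}
$$A\cdot D\cdot e^*\alpha=0\quad\text{\textit{for all} }\alpha\in\CH^2(X).$$

\pf
For $j\ge1$, let $X_j\subset X$ be the closed subset over which the fibers of $e$ have dimension at least $j$. Then $\dim X_j\le3-j$. By Chow's moving lemma [22] and linearity, we may assume that $\alpha$ is the class of a surface $V$ which meets $X_1$ in a finite set and does not meet $X_2$. Then $\dim e^{-1}(V)=2$, and $e^*\alpha$ is represented by a cycle supported on $e^{-1}(V)$.

By (1.3) there is a prime divisor $G\subset Z$ containing $e^{-1}(V)$ whose class is a positive rational multiple of $M$. We claim that $D\cdot C=0$ for every curve $C\subset G$. Apply (1.3) to the identity of $G$ and the ample divisor $A|_G$. We get an irreducible surface $F$ with $C\subset F\subset G$ whose class in $Z$ is a positive rational multiple of $MA$. Hence
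$$F\cdot A^2>0,\qquad F\cdot AD=0,\qquad F\cdot D^2=0 .$$
By the Hodge index theorem on a resolution of the surface $F$, the pull-back of $D$ to that resolution is numerically trivial. Some curve on the resolution maps onto $C$, which proves the claim.

The lemma follows, since $A\cdot e^*\alpha$ is represented by a $1$-cycle on $G$. $\square$

\head{2.4. Proof of Theorem 2.}
(i) Put $m=|\mathcal E|$. We first show that
\begin{equation}\tag{2.4.1}
\rho_1(Z)\ge\rho_1(S)+m+1 .
\end{equation}
Suppose that $f^*B+a\,[\sigma(S)]+\sum_\eps a_\eps[\overline T_\eps]\equiv0$, with $B\in N^1(S)$ and $a,a_\eps\in\Q$. The degree of this divisor on a general fiber of $f$ is $a$, so $a=0$. Its degree on a general fiber of $\overline T_\eps\to D_\eps$ equals its degree on the generic fiber $T_\eps$, which is $-a_\eps$ by (1.6.1). So $a_\eps=0$. Restricting to $\sigma(S)$ then gives $B\equiv0$. This proves (2.4.1).

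Choose an ample class $h_\eps$ on each surface $D_\eps$, and put
$$N'=\{\alpha\in N^2(Z)\mid f_*\alpha\equiv0,\ \ \kappa_\eps(\alpha)\cdot h_\eps=0\text{ for all }\eps\in\mathcal E\}.$$
This subspace has codimension at most $\rho_1(S)+m$. For $\alpha\in N'$, formula (2.2.2) and the Hodge index theorem on the $D_\eps$ give
$$\alpha^2=-\sum_\eps\kappa_\eps(\alpha)^2\ge0 .$$
A negative definite subspace meets $N'$ only in $0$. Hence $\nu(Z)\le\rho_1(S)+m\le\rho_1(Z)-1$, and equality follows from (1.2.1).

\medskip
(ii) Let $e:Z\to X$ be the given morphism, and take $L,A,M$ as in Lemma (2.3). By (1.2), it is enough to derive a contradiction from the existence of $\alpha\in N^2(X)$ with
$$L\alpha\equiv0,\qquad\alpha^2<0 .$$
We shall construct from $\alpha$ a negative definite subspace of $N^2(Z)$ of dimension $\rho_1(Z)$. Put $\beta=e^*\alpha$. By the projection formula,
\begin{equation}\tag{2.4.2}
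\beta^2=(\deg e)\,\alpha^2<0,\qquad \beta MD=\alpha\cdot L\cdot e_*D=0\quad\text{for all }D\in N^1(Z).
\end{equation}

The class $M$ is nef and $M^4>0$. Since a multiple of $A$ minus $M$ is ample, we also have $M^3A>0$ and $M^2A^2>0$. Define
\begin{align*}
U_0&=\{D\in N^1(Z)\mid M^3D=0\},\\
U_1&=\{D\in U_0\mid M^2D\equiv0\},\\
U_2&=\{D\in U_1\mid MAD\equiv0\}.
\end{align*}
Then $\dim U_0=\rho_1(Z)-1$. We apply (1.1.2) three times, with $BB'$ equal to $M^2$, $MA$ and $A^2$. The condition $BB'MD=0$ holds on $U_0$, $U_1$ and $U_2$ respectively. In the third case $A^2D\equiv0$ implies $D=0$. We obtain
\begin{equation}\tag{2.4.3}
\begin{aligned}
M^2D^2&<0&&\text{for }D\in U_0\setminus U_1,\\
MAD^2&<0&&\text{for }D\in U_1\setminus U_2,\\
A^2D^2&<0&&\text{for }D\in U_2\setminus\{0\}.
\end{aligned}
\end{equation}

Choose complements $U_0=V_0\oplus U_1$ and $U_1=V_1\oplus U_2$, and put $V_2=U_2$. The space $V=\Q\oplus V_0\oplus V_1\oplus V_2$ has dimension $\rho_1(Z)$. For a rational number $s>0$, define a linear map $\theta_s:V\to N^2(Z)$ by
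$$\theta_s(x,D_0,D_1,D_2)=x\beta+(M+s^2A)\,(D_0+s^{-1}D_1+s^{-2}D_2).$$
To compute its square we use (2.4.2), the relations $M^2D_1\equiv M^2D_2\equiv MAD_2\equiv0$, and the equality $\beta AD_2=0$ given by Lemma (2.3). The result is
\begin{align*}
\theta_s(x,D_0,D_1,D_2)^2={}&x^2\beta^2+2x\,\beta A\,(s^2D_0+sD_1)+M^2D_0^2\\
&+2MA\,(sD_0+D_1)^2+A^2\,(s^2D_0+sD_1+D_2)^2 .
\end{align*}
As $s\to0$, this quadratic form on $V$ tends to
$$x^2\beta^2+M^2D_0^2+2MAD_1^2+A^2D_2^2 ,$$
which is negative definite by (2.4.2) and (2.4.3). Negative definiteness is an open condition. So for small $s$ the map $\theta_s$ is injective and its image is negative definite. This gives $\nu(Z)\ge\rho_1(Z)$, contrary to the hypothesis. $\square$

\head{2.5. Proof of Theorem 1.}
Take $f:Z\to S$ and $e:Z\to X$ as in Proposition (2.1). The two parts of Theorem 2 give $\nu(X)=\rho_1(X)-1$. By (1.2) this is assertion (ii).

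For (i), let $\alpha\in\CH^2(X)$ be a cycle whose cohomology class $[\alpha]$ satisfies $L[\alpha]=0$. Then $L\alpha\equiv0$, so by (ii) either $\alpha^2>0$ or $\alpha\equiv0$. We must show that $[\alpha]=0$ in the second case.

If $\alpha\equiv0$, then $\beta=e^*\alpha$ is numerically trivial. So are the divisor classes $f_*\beta$ on $S$ and $\kappa_\eps(\beta)$ on $D_\eps$. By (1.1.1) these vanish in cohomology. Hence (2.2.1) gives
$$[\beta]=f^*a\quad\text{with }a=[\sigma^*\beta]\in H^4(S).$$
Let $d$ be the degree of $M=e^*L$ on the fibers of $f$. It is positive, since the generically finite morphism $e$ does not contract a general fiber. From $M[\beta]=e^*(L[\alpha])=0$ we get
$$0=f_*(M\cdot f^*a)=d\,a .$$
Thus $[\beta]=0$, and $[\alpha]=(\deg e)^{-1}e_*[\beta]=0$. This proves the conjecture in codimension $2$. In codimension $0$ it is trivial, and in codimension $1$ it is contained in (1.1). $\square$

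\head{2.6. Proof of Corollary 1.}
Let $Y\subset X$ be the intersection of $n-4$ general members of $|L|$. It is a smooth connected fourfold with
$$K_Y\cdot L^3=(K_X+(n-4)L)\,L^{n-1}<0 .$$
A smooth projective variety whose canonical divisor has negative degree with respect to an ample class is uniruled, in any characteristic ([18]; see also [13, II.5 and IV.1]). So Theorem 1 applies to $Y$.

Let $\alpha\in A^2(X)$ be nonzero with $L^{n-3}\alpha=0$. By the weak Lefschetz theorem, $\alpha|_Y\ne0$ and the Gysin map $H^6(Y)\to H^{2n-2}(X)$ is bijective. This map sends $L\cdot\alpha|_Y$ to $L^{n-3}\alpha=0$, so $\alpha|_Y$ is primitive. Therefore
$$\alpha^2L^{n-4}=(\alpha|_Y)^2>0 .$$
For a Fano fourfold the hypothesis holds for a multiple of any polarization, and the conjecture does not change when $L$ is replaced by a positive multiple. $\square$

\head{2.7. Remark.}
Let $e:Z\to X$ be the blow-up of a point of a smooth fourfold, with exceptional divisor $E$, and put $M=e^*L$. The class $\beta=E^2$ satisfies $M\beta=0$ and $\beta^2=-1$. So the inequality of Theorem 1 fails for nef and big classes, even on rational fourfolds. In (2.4) we therefore need more than $M\beta\equiv0$. The further use of the fact that $\beta$ comes from $X$ is Lemma (2.3).

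\head{2.8. Relation with the other standard conjectures.}
Let $I^j(X)$ be the kernel of $A^j(X)\to N^j(X)$. Conjecturally it is zero. For a uniruled fourfold, the argument of (2.5) shows that
$$L:I^2(X)\to I^3(X)\quad\text{is injective.}$$
Hence homological and numerical equivalence agree on $X$ in all codimensions as soon as they agree for $1$-cycles.

If $X=Y\times\PP^1$ with $Y$ an arbitrary smooth projective threefold, then $I^2(X)\cong I^2(Y)$. So the vanishing of $I^2$ for all uniruled fourfolds would imply its vanishing for all threefolds. Theorem 1 neither assumes nor proves this vanishing, and the same applies to the standard conjecture of Lefschetz type. Our argument also leaves open the definite form of the Hodge standard conjecture for fourfolds which are not uniruled.

\sect{References}

{\small
\begin{itemize}\setlength{\itemsep}{0pt}
\item[{[1]}] D.~Abramovich and F.~Oort, Stable maps and Hurwitz schemes in mixed characteristics, Contemp. Math. 276 (2001), 89--100.
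\item[{[2]}] G.~Ancona, Standard conjectures for abelian fourfolds, Invent. Math. 223 (2021), 149--212.
\item[{[3]}] M.~A.~de Cataldo and L.~Migliorini, The Hodge theory of algebraic maps, Ann. Sci. \'Ecole Norm. Sup. (4) 38 (2005), 693--750.
\item[{[4]}] A.~Conte and J.~P.~Murre, The Hodge conjecture for fourfolds admitting a covering by rational curves, Math. Ann. 238 (1978), 79--88.
\item[{[5]}] W.~Fulton, Intersection theory, Springer, Berlin, 1984.
\item[{[6]}] A.~Grothendieck, Standard conjectures on algebraic cycles, in Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, 1969, 193--199.
\item[{[7]}] S.~Harashita, An explicit form of the standard conjecture of Hodge type for Hermitian varieties, with $p$-adic applications, preprint (arXiv:2610.01731).
\item[{[8]}] K.~Ito, T.~Ito and T.~Koshikawa, The Hodge standard conjecture for self-products of K3 surfaces, arXiv:2206.10086.
\item[{[9]}] T.~Ito, Weight-monodromy conjecture for $p$-adically uniformized varieties, Invent. Math. 159 (2005), 607--656.
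\item[{[10]}] A.~J.~de Jong, Smoothness, semi-stability and alterations, Publ. Math. IHES 83 (1996), 51--93.
\item[{[11]}] J.-P.~Jouanolou, Th\'eor\`emes de Bertini et applications, Progr. Math. 42, Birkh\"auser, Boston, 1983.
\item[{[12]}] S.~L.~Kleiman, Algebraic cycles and the Weil conjectures, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, Amsterdam, 1968, 359--386.
\item[{[13]}] J.~Koll\'ar, Rational curves on algebraic varieties, Springer, Berlin, 1996.
\item[{[14]}] M.~Larson and E.~Partida, Hodge theory for combinatorial projective bundles, preprint (arXiv:2604.21925).
\item[{[15]}] Y.-P.~Lee and R.~Pandharipande, A reconstruction theorem in quantum cohomology and quantum $K$-theory, Amer. J. Math. 126 (2004), 1367--1379.
\item[{[16]}] T.~Matsusaka, The criteria for algebraic equivalence and the torsion group, Amer. J. Math. 79 (1957), 53--66.
\item[{[17]}] J.~S.~Milne, Polarizations and Grothendieck's standard conjectures, Ann. of Math. 155 (2002), 599--610.
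\item[{[18]}] Y.~Miyaoka and S.~Mori, A numerical criterion for uniruledness, Ann. of Math. 124 (1986), 65--69.
\item[{[19]}] J.~Nagel and M.~Saito, Relative Chow-K\"unneth decompositions for conic bundles and Prym varieties, Int. Math. Res. Not. (2009), 2978--3001.
\item[{[20]}] M.~Olsson, On proper coverings of Artin stacks, Adv. Math. 198 (2005), 93--106.
\item[{[21]}] OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, 2026 (github.com/openai/math).
\item[{[22]}] J.~Roberts, Chow's moving lemma, in Algebraic Geometry (Oslo, 1970), Wolters-Noordhoff, Groningen, 1972, 89--96.
\end{itemize}}

\end{document}
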